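\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dm}[1]{\langle #1\rangle}

\newtheorem*{TheoDavid}{Theorem (David, \cite{Dav})}
\newtheorem*{TheoN}{Theorem}
\newtheorem*{TheoNp}{Theorem (precise form)}
\newtheorem*{Theop}{Theorem for a prime level}
\newtheorem*{Hyp}{Hypothesis (H)}
\newtheorem*{Coro}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{notation}[proposition]{Notation}

\title[Homotheties and central zeros]{Homotheties in the Galois image of elliptic curves and central zeros of $L$-functions}
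\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve without complex multiplication, defined over its field of moduli, of degree $d$. We prove that either the mod $N$ Galois image of $E$ contains every homothety up to sign, or its projective image has index $O(d(1+R)^2\log^4N)$. Here $R$ is the largest number of weight two newforms of level dividing $N^2$, with one and the same non-trivial character, whose central value vanishes. The dependence on $d$ is optimal. Under an unproved non-vanishing hypothesis, it follows that the homotheties in the mod $p$ image of any elliptic curve over a field of degree $d$ have index $O_\varepsilon(d^{1+\varepsilon})$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This article shows that an elliptic curve with small Galois image can lack a homothety only if its field of moduli has large degree, or if many $L$-functions that are not self-dual vanish at the centre.

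We use the following notation. The letter $K$ denotes a number field, $d$ its degree over $\Q$, and $E$ an elliptic curve over $K$. For an integer $N\geq3$, we choose a basis of $E[N]$ and write $G_N\subset\GL_2(\Z/N\Z)$ for the image of the absolute Galois group of $K$. The group of homotheties is denoted by $Z$, and $\pm G_N$ is the group generated by $G_N$ and $-1$. We call $[\GL_2(\Z/N\Z):ZG_N]$ the \emph{projective index} of $G_N$. The letter $p$ stands for a prime at least $5$.

Serre proved in \cite{Se} that $G_p=\GL_2(\Fp)$ for large $p$ when $E$ has no complex multiplication, and he asked for a bound independent of $E$. The homotheties in $G_p$ have been of particular interest since Lang's work \cite{La} on torsion points of curves. For them the following uniform statement holds, where $h$ is the class number of $K$.

\begin{TheoDavid}
If $p$ is unramified in $K$ and $p>(1+3^{6dh})^2$, then the index of $G_p\cap Z$ in $Z$ divides $8$ or $12$.
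\end{TheoDavid}

The exponential comes from the bounds of Merel \cite{Me} and Oesterl\'e for torsion points; a new proof of Merel's theorem is given by Yap in \cite{Ya}. Turcas \cite{Tu} has deduced a positive answer to Serre's question, in every degree, from the Bombieri--Lang conjecture. He also reports \cite[\S1.4]{Tu} an announcement by Alp\"oge, so far without proofs, that $G_p$ contains $\SL_2(\Fp)$ in the absence of complex multiplication once $p$ exceeds a constant times $d^4$.

None of these results gives the true dependence on $d$, which one expects to be linear. The theorems below have this linear dependence, at the cost of a factor that counts central zeros. For a non-trivial Dirichlet character modulo $N$, consider the newforms $f$ of weight $2$ and level dividing $N^2$ that have this character and satisfy $L(f,1)=0$. Let $R(N)$ be the maximum of their number as the character varies.

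\begin{TheoN}
There is an effective absolute constant $C$ with the following property. Suppose that $E$ has no complex multiplication and that $K=\Q(j(E))$. Then, for every $N\geq3$, at least one of the following holds:
\begin{itemize}
\item the group $\pm G_N$ contains all the homotheties;
\item the projective index of $G_N$ is at most $C\,d\,(1+R(N))^2(\log N)^4$.
\end{itemize}
\end{TheoN}

The height of $E$, the discriminant of $K$ and its class number play no role. The factor $d$ cannot be replaced by $o(d)$ without a compensating loss in $N$ (Remark~\ref{rem:opt}).

For a prime level we can say more. Let $R_0(p)$ be the number of newforms of weight $2$ on $\Gamma_0(p)$ that have root number $+1$ and satisfy $L(f,1)=0$.

\begin{Theop}
There is an effective absolute constant $C'$ with the following property. Suppose that $E$ has no complex multiplication, that $K=\Q(j(E))$, and that
\[
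p>C'\,d\,(1+R(p)+R_0(p))^2(\log p)^4 .
\]
If $G_p$ does not contain $\SL_2(\Fp)$, then $\pm G_p$ contains all the homotheties and one of the following holds:
\begin{itemize}
\item $G_p$ lies in the normaliser of a non-split Cartan subgroup;
\item $G_p$ lies in a Borel subgroup, the corresponding $p$-isogenous curve is isomorphic over $\Qb$ to a Galois conjugate of $E$, and $d$ is even.
\end{itemize}
\end{Theop}

Both theorems are unconditional. To draw a uniform conclusion from them one must bound $R$ and $R_0$. No zero counted by these quantities is forced by a functional equation, and such zeros are expected to be very rare.

\begin{Hyp}
For every $\varepsilon>0$, one has $R(N)=O_\varepsilon(N^\varepsilon)$ and $R_0(p)=O_\varepsilon(p^\varepsilon)$.
\end{Hyp}

\begin{Coro}
Assume \emph{(H)}. For every $\varepsilon>0$ there is a constant $c$ such that the following hold for all $K$ and $E$.
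\begin{enumerate}
\item If $E$ has no complex multiplication and $K=\Q(j(E))$, the conclusion of the theorem for a prime level holds for all $p>c\,d^{1+\varepsilon}$.
\item For every $p$, the index of $G_p\cap Z$ in $Z$ is at most $c\,d^{1+\varepsilon}$. Hence a point of order $p$ is conjugate over $K$ to at least $(p-1)/(c\,d^{1+\varepsilon})$ of its multiples.
\item Every torsion point of $E(K)$ has order at most $c\,d^{1+\varepsilon}$.
\end{enumerate}
\end{Coro}

We have not been able to prove the corollary unconditionally. Hypothesis (H) is open, and the general non-vanishing theorems now available are far too weak to replace it. For any given $N$, however, $R(N)$ can be computed with modular symbols.

The closest earlier work concerns $X_1(p)$. Derickx, Kamienny, Stein and Stoll \cite{DKSS} apply to a point of small degree a Hecke correspondence that kills the rational points of the Jacobian, and then invoke the gonality. We take this strategy from them. Derickx and Stoll \cite{DS} use it to bound torsion primes by $3d+1$ for large $d$. Their hypothesis allows only logarithmically many unexpected central zeros in level $p$. Part (3) of the corollary is a statement of the same kind.

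Two things are different here. First, we produce the correspondence by the box principle, from many Hecke operators and all the homotheties at once. This makes the loss quadratic in the number of zeros \emph{per character}. Second, we work on arbitrary modular curves, geometrically connected or not, and this is what makes the homotheties visible.

Section~\ref{sec:mod} recalls what we need about modular curves. Section~\ref{sec:key} bounds from below the degree of a closed point that is moved by certain automorphisms. Section~\ref{sec:N} applies this bound to the homotheties. Section~\ref{sec:p} applies it to the Atkin--Lehner involution and proves the corollary.

\section{Modular curves and their Jacobians}\label{sec:mod}

We fix $N\geq3$ and a subgroup $G$ of $\GL_2(\Z/N\Z)$ that contains $-1$. Its index is denoted by $I$.

\subsection{Hecke correspondences}

Let $X_G$ be the modular curve attached to $G$, viewed as a smooth projective curve over $\Q$ (see \cite{DR}). It is connected, and its geometric components are permuted transitively by the Galois group of $\Q$. It has good reduction away from $N$.

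The non-cuspidal points of $X_G(\Qb)$ are the classes of pairs $(F,\alpha)$, where $F$ is an elliptic curve and $\alpha\colon(\Z/N\Z)^2\to F[N]$ is an isomorphism. Pairs are taken up to isomorphism and up to replacing $\alpha$ by $\alpha\circ g$ with $g\in G$. We call such a point \emph{admissible} if $F$ has no complex multiplication.

For $a\in(\Z/N\Z)^\times$ and a prime $q\nmid N$, put
\[
\dm a(F,\alpha)=(F,a\alpha),\qquad
T_q(F,\alpha)=\sum_{W}(F/W,\pi_W\circ\alpha).
\]
Here $W$ runs through the $q+1$ subgroups of order $q$ of $F$, and $\pi_W$ is the quotient map. These correspondences are defined over $\Q$ and commute with each other.

\subsection{Rational points of the Jacobian}\label{ssec:jac}

Let $J_G=\mathrm{Pic}^0_{X_G/\Q}$. A divisor defined over $\Q$ has the same degree on every geometric component. If its total degree is zero, it therefore has a class in $J_G(\Q)$.

For a newform $f$ of weight $2$, let $a_q(f)$ be its coefficients, $\epsilon_f$ its character, $K_f$ its coefficient field and $A_f$ the associated abelian variety over $\Q$. We use the following results.

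\begin{enumerate}
\item[(a)] (Eichler--Shimura theory; see \cite[Chapter 7]{Sh} and \cite[Appendix A]{RSZ}.) The variety $J_G$ is isogenous over $\Q$ to a product $\prod_f A_f^{m_f}$ with all $m_f\geq1$. The newforms $f$ are pairwise non-conjugate, their levels divide $N^2$, and the conductors of their characters divide $N$. On the factor $A_f^{m_f}$, the operators $T_q$ and $\dm a$ act as $a_q(f)$ and $\epsilon_f(a)$. The number $a_q(f)$ is an algebraic integer, of absolute value at most $2\sqrt q$ in every complex embedding.

\item[(b)] (Kato \cite[Corollary 14.3]{Ka}, with Shimura \cite{Sh2}.) If $A_f(\Q)$ is infinite, then $L(f^\sigma,1)=0$ for each of the $[K_f:\Q]$ conjugates $f^\sigma$ of $f$.
\end{enumerate}

The next lemma is used in the same way in \cite{DKSS}.

\begin{lemma}\label{lem:tors}
If $\ell$ is an odd prime not dividing $N$, then $T_\ell-1-\ell\dm\ell$ kills the torsion subgroup of $J_G(\Q)$.
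\end{lemma}

\begin{proof}
The Frobenius endomorphism $\Phi$ of the reduction of $J_G$ modulo $\ell$ satisfies the Eichler--Shimura relation $\Phi^2-T_\ell\Phi+\ell\dm\ell=0$. So the operator of the lemma kills $J_G(\mathbb F_\ell)$. Since $\ell$ is odd, reduction modulo $\ell$ is injective on the torsion of $J_G(\Q)$ \cite[Appendix]{Kz}.
\end{proof}

\subsection{Gonality}

\begin{lemma}\label{lem:gon}
Let $D_1$ and $D_2$ be distinct effective divisors on $X_G$, defined over $\Q$ and of the same degree. If $D_1-D_2$ has class zero in $J_G(\Q)$, then $\deg D_1\geq 7I/800$.
\end{lemma}

\begin{proof}
Let $m$ be the number of geometric components of $X_G$. Each of them is the modular curve of a congruence subgroup of index $I/m$ in $\mathrm{PSL}_2(\Z)$. By Abramovich \cite{Ab}, its gonality is at least $7I/(800m)$. The divisor $D_1-D_2$ is principal on every component. It is non-zero on one component, hence on all of them by Galois conjugation. Summing over the components gives the lemma.
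\end{proof}

\section{Closed points moved by automorphisms}\label{sec:key}

\begin{notation}\label{not:A}
In this section $\Delta$ is a finite abelian group of order $k\geq2$ acting on $X_G$, of one of two kinds:
\begin{enumerate}
\item[(i)] $G$ is arbitrary, and $\Delta=Z/(Z\cap G)$ acts through the operators $\dm a$;
\item[(ii)] $N=p$, $X_G=X_0(p)$, and $\Delta=\{1,w\}$, where $w$ is the Atkin--Lehner involution.
\end{enumerate}
In both cases the action is defined over $\Q$, commutes with the $T_q$, and preserves admissible points. On each factor $A_f^{m_f}$ of $J_G$, the group $\Delta$ acts through a character $\chi_f\colon\Delta\to K_f^\times$. In case (i), $\chi_f$ is $\epsilon_f$. In case (ii), $\chi_f(w)$ is minus the root number of $f$.

Let $\mathcal V$ be the set of those $f$ in the decomposition of $J_G$ for which $\chi_f\neq1$ and $A_f(\Q)$ is infinite. Put
\[
r=\sum_{f\in\mathcal V}[K_f:\Q].
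\]
By (b) of \S\ref{ssec:jac}, we have $r\leq(k-1)R(N)$ in case (i) and $r\leq R_0(p)$ in case (ii). All implied constants in this section are absolute and effective.
\end{notation}

\begin{proposition}\label{prop:key}
Let $D$ be a closed point of $X_G$ whose geometric points are admissible. Suppose that the $k$ closed points $aD$, for $a\in\Delta$, are distinct. Then
\[
\frac Ik\ll \deg(D)\Bigl(1+\frac rk\Bigr)^2(\log N)^4 .
\]
\end{proposition}

The proof rests on two lemmas. The first gives a correspondence of small degree that kills $J_G(\Q)\otimes\Q$. The second will show that this correspondence does not kill the divisor $D$.

\subsection{A short relation between Hecke operators}

\begin{lemma}\label{lem:box}
There are a finite set $S$ of primes not dividing $N$, and two distinct families $(U_q)_{q\in S}$ and $(U'_q)_{q\in S}$ of subsets of $\Delta$, each subset having $\lfloor k/2\rfloor$ elements, with the following properties:
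\begin{enumerate}
\item $\sum_{q\in S}(q+1)\ll(1+r/k)^2(\log N)^3$;
\item the correspondences
\[
u=\sum_{q\in S}\sum_{a\in U_q}aT_q\qquad\text{and}\qquad u'=\sum_{q\in S}\sum_{a\in U'_q}aT_q
\]
induce the same endomorphism of $J_G(\Q)\otimes\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_1\geq2$ be a constant to be fixed below, and put $s=\lceil c_1(1+r/k)\log N\rceil$. Let $S$ consist of the first $s$ primes not dividing $N$, and let $Q$ be the largest of them. As $N$ has at most $s$ prime factors, Chebyshev's estimate gives $Q\ll s\log s$.

Consider all the families $(U_q)_{q\in S}$ of subsets of $\Delta$ with $\lfloor k/2\rfloor$ elements. Their number is
\[
\binom{k}{\lfloor k/2\rfloor}^{s}\geq2^{ks/2}.
\]
The correspondence $u$ attached to such a family acts on $A_f^{m_f}$ as the algebraic integer
\[
u(f)=\sum_{q\in S}a_q(f)\sum_{a\in U_q}\chi_f(a).
\]
In every embedding, its absolute value is at most $B=ks\sqrt Q$.

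The vector $(u(f))_{f\in\mathcal V}$ lies in $\prod_{f\in\mathcal V}K_f\otimes\R$, a real vector space of dimension $r$. Give this space the supremum norm over all embeddings. A non-zero algebraic integer has a conjugate of absolute value at least $1$, so two distinct vectors of this form are at distance at least $1$. The open balls of radius $1/2$ around them are thus disjoint, and they lie in the ball of radius $B+1/2$. Comparing volumes, we find at most $(2B+1)^r$ distinct vectors.

Since $k\leq N$ and $r\leq\dim J_G\leq N^4$, we have $\log(2B+1)\ll\log N+\log c_1$. On the other hand, $ks\geq c_1(k+r)\log N$. We can therefore fix $c_1$, once and for all, so that
\[
2^{ks/2}>(2B+1)^r .
\]
Two distinct families then give correspondences $u$ and $u'$ with $u(f)=u'(f)$ for all $f\in\mathcal V$.

If $\chi_f=1$, we also have $u(f)=u'(f)$, because all the subsets have the same size. For the remaining $f$, the group $A_f(\Q)$ is finite. This proves (2). Finally, $\sum_{q\in S}(q+1)\ll s^2\log s$ and $\log s\ll\log N$, which gives (1).
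\end{proof}

\subsection{Hecke operators on admissible divisors}

\begin{lemma}\label{lem:free}
Let $Y$ be a non-zero finite linear combination of admissible points, with complex coefficients.
\begin{enumerate}
\item The divisors $T_qY$, for primes $q\nmid N$, are linearly independent.
\item For every prime $\ell\nmid N$, one has $(T_\ell-1-\ell\dm\ell)Y\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
All these operators preserve the geometric isogeny class of the underlying curve. So we may assume that every curve occurring in $Y$ is isogenous to one curve $F_0$, which has no complex multiplication.

For such a curve $F$, the group $\mathrm{Hom}(F_0,F)$ is infinite cyclic, and its generators are the cyclic isogenies from $F_0$ to $F$. Let $\nu(F)$ be their degree. For a non-zero divisor $Y'$, let $\nu(Y')$ be the largest value of $\nu$ on its support. We claim that
\begin{equation}\label{eq:nu}
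T_qY\neq0\qquad\text{and}\qquad\nu(T_qY)=q\,\nu(Y).
\end{equation}

Let $\psi$ generate $\mathrm{Hom}(F_0,F)$, and let $W\subset F$ have order $q$. The isogeny $\pi_W\circ\psi$ is cyclic, unless $W=\psi(F_0[q])$, in which case it is $q$ times a cyclic isogeny. Hence $\nu(F/W)=q\,\nu(F)$ for all $W$ but at most one, and for that one $\nu(F/W)=\nu(F)/q$. In particular, $\nu$ is at most $q\,\nu(Y)$ on the support of $T_qY$.

Now choose $y$ in the support of $Y$ with $\nu(y)=\nu(Y)$, and a point $y'=(F',\alpha')$ of $T_qy$ with $\nu(y')=q\,\nu(Y)$. Let $z=(F,\alpha)$ be any point in the support of $Y$ such that $y'$ occurs in $T_qz$. Then $\nu(z)=\nu(Y)$, and the cyclic isogeny $F_0\to F'$ factors through an isogeny $\pi\colon F\to F'$ of degree $q$. Thus $F$ is the quotient of $F_0$ by the subgroup of index $q$ in the kernel of $F_0\to F'$. The isogeny $\pi$ is unique up to sign and is bijective on $N$-torsion. Since $-1\in G$, the class of $\alpha$ is determined by that of $\alpha'$. Therefore $z=y$, and the coefficient of $y'$ in $T_qY$ is non-zero. This proves \eqref{eq:nu}.

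Assertion (1) follows, because the divisors $T_qY$ have distinct values of $\nu$. So does (2), because $\dm\ell$ does not change $\nu$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

Take $S$, $u$ and $u'$ as in Lemma~\ref{lem:box}, and write
\[
v=u-u'=\sum_{q\in S}v_qT_q,\qquad v_q=\sum_{a\in U_q}a-\sum_{a\in U'_q}a\in\Z[\Delta].
\]
Each $v_q$ has augmentation zero, and at least one $v_q$ is non-zero.

We first show that the class of $vD$ is torsion. The divisor $vD$ has degree zero. As $v_q\sum_{a\in\Delta}a=0$ for every $q$, we have
\[
k\,vD=v\Bigl(kD-\sum_{a\in\Delta}aD\Bigr).
\]
The divisor in brackets defines a point of $J_G(\Q)$, and $v$ kills $J_G(\Q)\otimes\Q$. So the class of $vD$ is torsion.

We next show that the divisor $vD$ is non-zero. Choose a complex character $\chi$ of $\Delta$ such that some $\chi(v_q)$ is non-zero, and put $e_\chi=\sum_a\chi(a)^{-1}a$. The closed points $aD$ are distinct, so $e_\chi D\neq0$. By Lemma~\ref{lem:free}(1),
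\[
e_\chi vD=\sum_{q\in S}\chi(v_q)\,T_q(e_\chi D)\neq0 .
\]

Let $\ell$ be the smallest odd prime not dividing $N$, so that $\ell\ll\log N$. We have $(T_\ell-1-\ell\dm\ell)vD=D_1-D_2$, where
\[
D_1=T_\ell uD+(1+\ell\dm\ell)u'D,\qquad D_2=T_\ell u'D+(1+\ell\dm\ell)uD .
\]
These two divisors are effective, defined over $\Q$ and of the same degree. They are distinct by Lemma~\ref{lem:free}(2), and their difference has class zero by Lemma~\ref{lem:tors}. Lemma~\ref{lem:gon} now gives
\[
\frac{7I}{800}\leq\deg D_1\leq(\ell+1)\,k\,\deg(D)\sum_{q\in S}(q+1).
\]
The proposition follows from Lemma~\ref{lem:box}(1). \qed

\section{Case of an arbitrary level}\label{sec:N}

The first theorem of the introduction follows from the next statement, since $r\leq(k-1)R(N)$. Here only the newforms that occur in one particular Jacobian are counted, and only their average number per character matters.

\begin{TheoNp}
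Suppose that $E$ has no complex multiplication and that $K=\Q(j(E))$. Put $G=\pm G_N$ and $k=[Z:Z\cap G]$, and suppose that $k\geq2$. Let $r$ be as in case \emph{(i)} of Notation~\ref{not:A}. Then the projective index of $G_N$ is at most
\[
C\,d\,\Bigl(1+\frac rk\Bigr)^2(\log N)^4 .
\]
\end{TheoNp}

\begin{proof}
Let $\alpha$ be the chosen basis of $E[N]$. The point $x=(E,\alpha)$ of $X_G$ is admissible and rational over $K$. Its residue field contains $j(E)$, so it is equal to $K$. Hence the closed point $D$ below $x$ has degree $d$.

Suppose that $\dm aD=D$. Then $\dm ax=\sigma x$ for some $\sigma\in\mathrm{Gal}(\Qb/\Q)$. Comparing $j$-invariants shows that $\sigma$ fixes $K$, so that $\dm ax=x$. The only automorphisms of $E$ are $\pm1$, and it follows that the homothety $a$ lies in $G$.

The translates of $D$ under $\Delta=Z/(Z\cap G)$ are therefore distinct. The projective index of $G_N$ equals $I/k$, and Proposition~\ref{prop:key} gives the bound.
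\end{proof}

\begin{remark}\label{rem:opt}
There are curves that lack a homothety and have projective index $\gg d$, with $d$ arbitrarily large.

Let $p\equiv1\pmod 4$, and let $G$ be the group of upper triangular matrices whose first diagonal entry is a square. The curve $X_G$ is a quotient of $X_1(p)$. It has a rational cusp and genus $O(p)$, and the function $j$ has degree $2(p+1)$ on it. By Riemann--Roch and Bertrand's postulate, there is a function $t\in\Q(X_G)$ of prime degree $e$, with $2(p+1)<e\ll p$. The degrees of $t$ and $j$ are coprime, so $\Q(X_G)=\Q(t,j)$.

By Hilbert's irreducibility theorem, infinitely many rational fibres of $t$ are closed points of degree $e$ whose residue field is generated by $j$. Only finitely many of them have complex multiplication. The others give curves $E$ over $\Q(j(E))$ with $d=e\ll p$ and $\pm G_p\subset G$. For these curves $\pm G_p$ contains no homothety of non-square ratio, and the projective index is at least $p+1$.
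\end{remark}

\section{Case of a prime level}\label{sec:p}

In \S\ref{ssec:red} and \S\ref{ssec:irr} we work under the assumptions of the theorem for a prime level, with $C'$ large enough.

\subsection{Reducible representations}\label{ssec:red}

\begin{lemma}\label{lem:flip}
Let $W\subset E[p]$ be a subgroup of order $p$ defined over an extension of $K$ of degree at most $2$. Then the closed point of $X_0(p)$ below $x=(E,W)$ is stable under $w$. Moreover, some $\sigma\in\mathrm{Gal}(\Qb/\Q)$ exchanges $j(E)$ and $j(E/W)$.
\end{lemma}

\begin{proof}
This closed point has degree at most $2d$. If it were not stable under $w$, case (ii) of Proposition~\ref{prop:key} would give $p+1\ll d(1+R_0(p))^2(\log p)^4$, contrary to our assumption on $p$. So $\sigma x=wx$ for some $\sigma$. As $w$ is defined over $\Q$, we also have $\sigma(wx)=x$.
\end{proof}

\begin{proposition}\label{prop:borel}
If $G_p$ stabilises a line $W$, then $j(E/W)$ is conjugate to $j(E)$ and $d$ is even.
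\end{proposition}

\begin{proof}
The first assertion is contained in Lemma~\ref{lem:flip}. The point $(E,W)$ has exactly $d$ conjugates, and $w$ permutes them. It fixes none of them, since a curve without complex multiplication has no endomorphism of degree $p$. So $d$ is even.
\end{proof}

\subsection{The other maximal subgroups}\label{ssec:irr}

The next argument uses the action of the Galois group on the tree of $p$-isogenies, as in Elkies's work \cite{El} on $\Q$-curves.

\begin{proposition}\label{prop:split}
The group $G_p$ is not contained in the normaliser of a split Cartan subgroup.
\end{proposition}

\begin{proof}
Suppose that it is. Then Lemma~\ref{lem:flip} applies to two distinct lines $W_1$ and $W_2$. We consider curves up to isomorphism over $\Qb$, and put $E_i=E/W_i$. Let $\sigma_i$ exchange $E$ and $E_i$, and put $\tau=\sigma_2\sigma_1$. Then $\tau E_1=E_2$ and $\tau E=\sigma_2E_1$. In the sequence
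\[
E_1,\ E,\ \tau E_1,\ \tau E,\ \tau^2E_1,\ \tau^2E,\ \dots
\]
consecutive terms are therefore linked by isogenies of degree $p$.

We have $E_1\neq E_2$, because $E$ has no complex multiplication. This gives $\tau E_1\neq E_1$, and also $\tau E=\sigma_2E_1\neq\sigma_2E_2=E$. Applying powers of $\tau$, we see that terms two steps apart are always distinct. So the chain of isogenies never backtracks, and there is a cyclic isogeny of degree $p^{2n}$ from $E$ to $\tau^nE$ for every $n\geq0$. The curves $\tau^nE$ are then pairwise distinct. This is impossible, since $j(E)$ has finitely many conjugates.
\end{proof}

\subsection{Proofs of the theorem for a prime level and of the corollary}

By Dickson's classification \cite[\S2]{Se}, a subgroup of $\GL_2(\Fp)$ that does not contain $\SL_2(\Fp)$ lies in a Borel subgroup, or lies in the normaliser of a Cartan subgroup, or has projective image $\mathfrak A_4$, $\mathfrak S_4$ or $\mathfrak A_5$ of order prime to $p$. In each case its projective index is at least $p$.

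\begin{proof}[Proof of the theorem for a prime level]
Suppose that $G_p$ does not contain $\SL_2(\Fp)$. Its projective index is then at least $p$. If $C'\geq C$, the first theorem shows that $\pm G_p$ contains $Z$.

For $C'$ large enough we have $p>20d+1$. This excludes the projective images $\mathfrak A_4$, $\mathfrak S_4$ and $\mathfrak A_5$, by the proposition in the introduction of \cite{Dav}. Proposition~\ref{prop:split} excludes the normaliser of a split Cartan subgroup, and Proposition~\ref{prop:borel} describes the Borel case.
\end{proof}

\begin{proof}[Proof of the corollary]
Under (H), an inequality $N\ll d(1+R(N))^2(\log N)^4$ implies $N\ll_\varepsilon d^{1+\varepsilon}$. For $N=p$ the same is true with $R(p)+R_0(p)$ in place of $R(N)$. This proves (1).

Suppose that $E$ has complex multiplication by an order $\mathcal O$ of a quadratic field $L$. By \cite[Corollary 1.5]{BC}, the Galois image over $KL$ has index at most $\#\mathcal O^\times\cdot[KL:L(j(E))]\leq6d$ in $(\mathcal O/N\mathcal O)^\times$. So $G_N\cap Z$ has index at most $6d$ in $Z$, which gives (2). If $E(K)$ has a point of order $N$, then $G_N\cap Z$ is trivial. Hence $\varphi(N)\leq6d$, which gives (3).

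Suppose now that $E$ has no complex multiplication. Let $d_0$ be the degree of $j(E)$, and let $G_N^0$ be the Galois image of a model of $E$ over $\Q(j(E))$. Over $K$ the two curves are quadratic twists of each other. So, for a suitable choice of bases, $\pm G_N$ is a subgroup of $\pm G_N^0$ of index at most $d/d_0$. In particular,
\[
[Z:Z\cap G_N]\leq 2\,(d/d_0)\,[Z:Z\cap\pm G_N^0].
\]

We prove (2). If $\pm G^0_p$ contains $Z$, the index $[Z:Z\cap G_p]$ is at most $2d$. If $G_p^0$ contains $\SL_2(\Fp)$, then $G_p^0$ has index at most $d_0$ in $\GL_2(\Fp)$, because its determinant is the cyclotomic character; again $[Z:Z\cap G_p]\leq2d$. In the remaining case, the first theorem gives $p\leq Cd(1+R(p))^2(\log p)^4$, and so $[Z:Z\cap G_p]<p\ll_\varepsilon d^{1+\varepsilon}$.

We prove (3). Let $P\in E(K)$ have order $N\geq3$. If $\pm G_N^0$ contains $Z$, then $\varphi(N)\leq2d$, since $G_N\cap Z$ is trivial. Otherwise the first theorem bounds the projective index of $G_N$ by
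\[
(d/d_0)\cdot Cd_0(1+R(N))^2(\log N)^4 .
\]
This index is at least $N$, because $ZG_N$ stabilises the subgroup generated by $P$. In both cases $N\ll_\varepsilon d^{1+\varepsilon}$.
\end{proof}

\end{document}
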